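# Slowdown estimates and non-Gaussian fluctuations in first-passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study first-passage percolation on $\mathbb Z^d$, $d\ge2$, for a class of edge weights that contains the exponential and uniform distributions. We prove that in the plane the passage time does not satisfy a central limit theorem. No normalization of $T(0,x)$ converges to a Gaussian as $|x|\to\infty$, and the same is true of the passage time to a line in almost every direction. In every dimension, we show that the variance controls the exponential moments, and that the random and non-random fluctuations have the same exponent. The main tool is an upper tail estimate of volume order that holds on the scale of the fluctuations. Nothing is assumed about the limit shape.

## 1. Introduction

### 1.1. Background

Let $d\ge2$. Give the edges of $\mathbb Z^d$ i.i.d. non-negative weights $t_e$, with finite mean and no atoms. For a path $\gamma$ let $T(\gamma)=\sum_{e\in\gamma}t_e$, and let $T(x,y)$ be the infimum of $T(\gamma)$ over paths from $x$ to $y$. There is a norm $\mu$ on $\mathbb R^d$, the *time constant*, such that
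$$\mu(x)\le \mathbb E\,T(0,x)=\mu(x)+o(|x|);$$
see [19, 6]. The *random* and *non-random fluctuations* are
$$\sigma(x)=\sqrt{\operatorname{Var}T(0,x)},\qquad \Delta(x)=\mathbb E\,T(0,x)-\mu(x).$$
For a Euclidean unit vector $u$ we also consider the passage time to a hyperplane,
$$T_n^u=\inf\{T(0,y):\langle y,u\rangle\ge n\}.$$

### 1.2. Main goal

The Kardar–Parisi–Zhang picture makes three predictions that do not involve the value of any exponent. First, the passage time is not asymptotically Gaussian. Second, the power of $|x|$ that gives its standard deviation also governs its tails. Third, $\Delta$ and $\sigma$ grow with the same power of $|x|$; this is usually written $\gamma=\chi$. See [6, Chapter 3]. We prove the first prediction in the plane, and the other two in every dimension.

### 1.3. The condition on the weights

**Definition 1.** The weights are *admissible* if their law has no atoms and is the law of $\psi(g)$, where $g$ is a standard Gaussian vector in some $\mathbb R^p$, $\psi\ge0$, and $\psi-\frac\kappa2|\cdot|^2$ is concave for some $\kappa>0$.

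The exponential law is admissible, with $p=2$ and $\psi(g)=|g|^2/2$. So is every law with a positive Lipschitz density on a compact interval of $[0,\infty)$: take for $\psi$ its quantile function composed with the Gaussian distribution function. The weights are assumed admissible throughout.

### 1.4. Known results

Kesten [20] proved $\sigma(x)^2\le C|x|$. Benjamini, Kalai and Schramm [9] gained a factor $\log|x|$, and exponential concentration on that scale is known for general weights [15]. Alexander's method [1, 2] gives $\Delta(x)\le C\sqrt{|x|\log|x|}$; see [16]. These bounds are all on scales fixed in advance, which are expected to exceed the true one by a power. In the plane, Newman and Piza [23] proved a polynomial lower bound on $\sigma$ in directions of curvature.

On the true scale, the lattice results are conditional. The proofs of the KPZ relation by Chatterjee [12] and by Auffinger and Damron [4] assume that exponential moments and the variance define the same exponent. Under such an assumption Alexander's method yields $\gamma\le\chi$, and Auffinger, Damron and Hanson [5] obtain $\gamma\ge\chi$. Ganguly and Hegde [17] derive the tail exponents $3/2$ and $3$ in planar last-passage percolation from assumptions of curvature and of stretched exponential tails.

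The closest unconditional work is by Basu, Sidoravicius and Sly [7]. For planar *rotationally invariant* models they prove stretched exponential concentration on the scale $\sigma$, and $\Delta\asymp\sigma$. Rotational invariance is also the basis of the variance bounds in [8, 3].

Gaussian limits do occur in critical first-passage percolation [21] and in thin cylinders [13]. Non-Gaussian limits are known in exactly solvable directed models [18]. To our knowledge, a central limit theorem has not previously been ruled out for any continuous weight distribution on $\mathbb Z^2$.

### 1.5. Main results

**Definition 2.** A family of random variables indexed by $n\in\mathbb N$ or by $x\in\mathbb Z^d$ is *skewed* if the following holds. Along some sequence of indices tending to infinity, the variables, normalized to have mean $0$ and variance $1$, converge in law to a variable $Z$ such that, for some $\beta>2$,
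$$\mathbb P(Z>t)\le Ce^{-ct^\beta}\quad(t\ge0),\qquad \limsup_{\theta\to\infty}\theta^{-2}\log\mathbb E\,e^{-\theta Z}>0 .$$

Such a $Z$ is not constant. It is not symmetric about any point, because $\log\mathbb Ee^{\theta Z}=o(\theta^2)$ as $\theta\to\infty$. By convergence of types, no centering and scaling can make a skewed family converge to a Gaussian, or to any other non-degenerate symmetric law.

**Theorem 1.1.**

1. *Let $d=2$. Then $(T(0,x))_{x\in\mathbb Z^2}$ is skewed, and $(T^u_n)_{n\ge1}$ is skewed for almost every $u$. In particular, these families do not satisfy a central limit theorem.*
2. *Let $d\ge2$ and let $u$ be arbitrary. Then each of the families $(T(0,x))_x$ and $(T_n^u)_n$ is skewed, unless its variance grows more slowly than every power of the distance.*

Let $\sigma_n=1+\max_{|x|\le n}\sigma(x)$ and $\Delta_n=1+\max_{|x|\le n}\Delta(x)$.

**Theorem 1.2.** *Let $d\ge2$ and $0<\delta<1$. There is $C$ such that for all $n\ge1$ and $|x|\le n$,*
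$$C^{-1}n^{-\delta}\sigma_n\le\Delta_n\le Cn^{\delta}\sigma_n,\qquad \mathbb E\exp\left(\frac{|T(0,x)-\mu(x)|}{Cn^\delta\sigma_n}\right)\le2 .$$

Thus $\log\sigma_n/\log n$ and $\log\Delta_n/\log n$ have the same limit points. When the comparison is with a fixed power, nothing at all is lost.

**Theorem 1.3.** *Let $d\ge2$ and $0<\alpha<1$. The following are equivalent.*

1. $\sigma(x)=O(|x|^\alpha)$.
2. $\Delta(x)=O(|x|^\alpha)$.
3. *There are $c,C>0$ such that for all $x\ne0$ and $t\ge0$,*
$$\mathbb P\big(T(0,x)\le\mu(x)-t|x|^\alpha\big)\le \exp\big(-ct^{1/(1-\alpha)}\big),$$
$$\mathbb P\big(T(0,x)\ge\mu(x)+t|x|^\alpha\big)\le C\exp\big(-ct^{d/(1-\alpha)}\big)+C\exp\Big(-\frac{ct|x|^\alpha}{\log(2+|x|)}\Big).$$

For $d=2$, the conjectured variance bound $O(|x|^{2/3})$ therefore implies by itself tail bounds with the Tracy–Widom exponents $3/2$ and $3$. The last term accounts for slow edges near the endpoints. For exponential weights it is needed, up to the logarithm.

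### 1.6. Remark about what is not proved

Theorem 1.1 does not identify the limit law. Its first part does not cover a direction chosen in advance, such as a coordinate axis. For $d\ge3$ we do not exclude the subpolynomial alternative in its second part.

### 1.7. Method and structure of the paper

The key idea comes from Berger's slowdown estimates for ballistic random walk in random environment [10]. He builds an auxiliary walk that is steered by cheap forced corrections and is sent in a random direction for $M$ steps on every scale. Any given block is then met with probability about $M^{1-d}$, so about $M^d$ blocks must be bad in order to slow the walk down. We carry this out for paths in a random metric, with blocks adapted to the unknown size of the fluctuations. The upper tail that results is too thin to be Gaussian.

Two other known ideas supply the blocks. One is Chen's Gaussian convexity theorem [14], which is related to an inequality of Paouris and Valettas [24] and was recently applied to polymers in [22]. The other is Alexander's use of skeletons and convex hulls [1, 2]. The forced corrections remove the logarithm that his method usually loses.

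In Section 2 we define the scales, state two propositions, and deduce Theorems 1.2 and 1.3 from them. Section 3 defines the blocks, and Section 4 constructs the corrections and the steps of the auxiliary path. The two propositions are proved in Sections 5 and 6. Theorem 1.1 is proved in Section 7.

### 1.8. Conventions

Constants $c,C>0$ may change from line to line. They depend only on $d$, on the weight distribution and on the parameter $K$ introduced below, unless the context shows otherwise. For $b>0$ we write
$$F\preceq(a,b)\quad\text{if}\quad \mathbb E\,e^{(F-a)/b}\le1 .$$
This implies $\mathbb EF\le a$ and $\mathbb P(F\ge a+s)\le e^{-s/b}$. It remains true when $a$ or $b$ is increased. If $F_i\preceq(a_i,b_i)$, then $\sum F_i\preceq(\sum a_i,\sum b_i)$ by convexity. If the $F_i$ are independent, then $\sum F_i\preceq(\sum a_i,\max b_i)$.

Multiplying all weights by a constant, we assume $\kappa\le2^{-7}$. Since $\psi(g)\le C+C|g|+\kappa|g|^2/2$, we have $\mathbb Ee^{t_e}<\infty$. So a fixed self-avoiding path with $r$ edges satisfies
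$$T(\gamma)\preceq(Cr,1).\tag{1.1}$$

## 2. Laplace transforms and scales

### 2.1. A convexity inequality

For a random variable $F$ that is bounded below, put
$$f_\lambda[F]=-\lambda^{-1}\log\mathbb E\,e^{-\lambda F}\quad(\lambda>0),\qquad f_0[F]=\mathbb EF.$$
This is non-increasing in $\lambda$. If $F$ and $G$ are increasing functions of the weights, the Harris inequality gives
$$f_\lambda[F+G]\le f_\lambda[F]+f_\lambda[G].\tag{2.1}$$
The next lemma is a version of [14, Theorem 1] for semiconcave functions, and its proof follows the same lines.

**Lemma 2.1.** *Let $F$ be a constant plus the infimum of $T(\gamma)$ over a non-empty family of self-avoiding paths. Write $f_\lambda=f_\lambda[F]$. For $0<\lambda\le1/(4\kappa)$,*
$$f_0-f_\lambda\le(1+4\kappa\lambda)(f_\lambda-f_{2\lambda}),\tag{2.2}$$
$$F\preceq(6f_\lambda-5f_{2\lambda},\,1/\lambda).\tag{2.3}$$

*Proof.* By approximation we may assume that the family is finite, and replace $F$ by its minimum with a constant. Then $F$ is a bounded function of a finite-dimensional Gaussian vector, and $F-\frac\kappa2|\cdot|^2$ is concave, being a minimum of concave functions. Hence
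$$F(x+y)+F(x-y)\le2F(x)+\kappa|y|^2.$$
Let $B$ be the value at time $1$ of a standard Brownian motion. The Boué–Dupuis formula [11] states that for every bounded measurable $G$,
$$-\log\mathbb E\,e^{-G(B)}=\inf_v\big(\mathbb E\,G(B+V)+H\big).$$
Here $v$ ranges over progressively measurable processes, $V=\int_0^1v_s\,ds$ and $H=\frac12\mathbb E\int_0^1|v_s|^2ds$. Note that $\mathbb E|V|^2\le2H$.

Choose $v$ with $\mathbb EF(B+V)+H/\lambda\le f_\lambda+\delta$. Since $f_{2\lambda}\le\mathbb EF(B+V)+H/(2\lambda)$, we get $H\le2\lambda(f_\lambda-f_{2\lambda}+\delta)$. Using the process $2v$,
$$f_0+f_{2\lambda}\le\mathbb EF(B)+\mathbb EF(B+2V)+\frac{2H}\lambda\le2f_\lambda+2\delta+2\kappa H.$$
Letting $\delta\to0$ gives (2.2). In particular, $f_0\le3f_\lambda-2f_{2\lambda}$.

Next, for every $v$ with $H<\infty$,
$$\mathbb EF(B+V)-\frac H\lambda\le2f_0-\mathbb EF(B-V)-\frac H{2\lambda}\le2f_0-f_{2\lambda}\le 6f_\lambda-5f_{2\lambda}.$$
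The supremum of the left side is $\lambda^{-1}\log\mathbb Ee^{\lambda F}$. This proves (2.3). ∎

### 2.2. The scales

Let $\mathcal H$ be the set of linear functionals $h$ with $\max\{h(y):\mu(y)\le1\}=1$. For $h\in\mathcal H$ and $r>0$ define
$$S(x,y)=T(x,y)-h(y-x),\qquad D(y)=\mu(y)-h(y)\ge0,$$
$$F_r=\inf\{T(0,y):h(y)\ge r\}-r.$$
For a path $\gamma$ from $x$ to $y$ let $S(\gamma)=T(\gamma)-h(y-x)$. Note that $\mathbb ES(0,y)\ge D(y)$. Put
$$\varepsilon_h(\lambda)=\sup_{y\in\mathbb Z^d\setminus\{0\}}\frac{(-f_\lambda[S(0,y)])_+}{\mu(y)},\qquad\bar\varepsilon(\lambda)=\sup_{h\in\mathcal H}\varepsilon_h(\lambda).$$
These functions are non-decreasing and take values in $[0,1]$. Choosing $h$ with $h(y)=\mu(y)$ shows that
$$\mathbb E\,e^{-\lambda(T(0,y)-\mu(y))}\le e^{\lambda\bar\varepsilon(\lambda)\mu(y)}.\tag{2.4}$$
By (2.2), for $0<\lambda\le32$,
$$f_\lambda[S(0,y)]\ge\tfrac13D(y)-\tfrac23\varepsilon_h(2\lambda)\mu(y).\tag{2.5}$$
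Hence $\varepsilon_h(\lambda)\le\frac23\varepsilon_h(2\lambda)$ in this range, and $\varepsilon_h(2)\le(2/3)^5<1/6$.

**Definition 3.** Fix $K>1$. Let $\varepsilon$ be either $\varepsilon_h$ for one fixed $h$ (*directional scales*) or $\bar\varepsilon$ (*uniform scales*). Define
$$q_k=2^k,\qquad\eta_0=\tfrac16,\qquad\eta_{k}=\max\big(\varepsilon(2/q_{k}),\,\eta_{k-1}/K\big),\qquad m_k=q_k/\eta_k.$$
An index $k\ge1$ is *active* if $\eta_k=\varepsilon(2/q_k)$.

One should think of $q_k$ as a bound on the fluctuations at distance $m_k$, which is attained when $k$ is active. The definition gives
$$\varepsilon(2/q_k)\le\eta_k\le\tfrac16,\qquad K^{-1}\le\eta_{k+1}/\eta_k\le\max(\tfrac23,K^{-1}).\tag{2.6}$$
So $2\le m_k/m_{k-1}\le2K$, and the ratio equals $2K$ when $k$ is not active.

With directional scales, $h$ below is the fixed functional. With uniform scales, $h$ is any element of $\mathcal H$. In both cases the constants in the next two propositions do not depend on $h$.

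**Proposition 2.2 (slowdown).** *Let $M\ge1$ and $l\ge0$ be integers, and put*
$$a=CMq_l,\qquad b=C(l+1+q_lM^{1-d}),$$
*where $C$ is a large enough constant.*

1. *If $0<r\le Mm_l$, then $F_r\preceq(a,b)$.*
2. *With uniform scales, if $\mu(x)\le Mm_l$, then $T(0,x)-\mu(x)\preceq(a,b)$.*

**Proposition 2.3 (speedup).**

1. *If $k\ge1$ and $\varepsilon_h(2/q_k)>\eta_k/2$, then there is $z\in\mathbb Z^d$ with*
$$m_k\le h(z)\le\mu(z)\le Cm_k,\qquad f_{2/q_k}[S(0,z)]\le-q_k.$$
2. *For all $k\ge0$ and $r>0$, we have $\mathbb E\,e^{-F_r/q_k}\le Ce^{r/m_k}$.*

When $k$ is active, the hypothesis of Proposition 2.3(1) holds for the fixed $h$ with directional scales, and for some $h$ with uniform scales.

### 2.3. Proofs of Theorems 1.2 and 1.3, assuming the propositions

We use uniform scales in this subsection.

**Lemma 2.4.** *For every large enough active $k$ there is $z\in\mathbb Z^d$ with $\mu(z)\le Cm_k$, $\sigma(z)\ge cq_k$ and $\Delta(z)\ge cq_k$.*

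*Proof.* Take $h$ and $z$ from Proposition 2.3(1), and let $X=(T(0,z)-\mu(z))/q_k$. Since $X\le S(0,z)/q_k$, we have $\mathbb Ee^{-2X}\ge e^2$. By (2.4) and (2.6), $\mathbb Ee^{-4X}\le C$. The Paley–Zygmund inequality gives $\mathbb P(X\le-\frac12)\ge c$. As $\mathbb EX\ge0$, it follows that $\operatorname{Var}X\ge c$ and $\mathbb EX_+\ge c$. This proves the bound on $\sigma(z)$. Proposition 2.2 gives $X\preceq(C,C)$, so $\mathbb P(X\ge c_1)\ge c_1$ for some constant $c_1>0$.

For an integer $N$ let
$$X_i=\frac{T((i-1)z,iz)-\mu(z)}{q_k},\qquad X'=\frac{T(0,Nz)-\mu(Nz)}{q_k}\le\sum_{i=1}^NX_i.$$
By the Harris inequality, $\mathbb P(\sum X_i\ge c_1N)\ge c_1^N$.

Apply Proposition 2.2 to $Nz$, with $l=k+j$ and $M=\lceil N\mu(z)/m_l\rceil$. We have
$$Mq_l\le(CN\eta_l/\eta_k+2^j)q_k,\qquad M\ge N(2K)^{-j}.$$
Fix $j$ to be a large constant. For $N$ large, and $k$ large in terms of $N$, we get $X'\preceq(c_1N/4,CN^{1-d})$. Hence $\mathbb P(X'\ge c_1N/2)\le e^{-cN^d}$. Since $d\ge2$, we can fix $N$ so that this is at most $c_1^N/2$. Using $\mathbb EX'\ge0$,
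$$\frac{N\Delta(z)}{q_k}\ge\mathbb E\Big[\sum X_i-X'\Big]\ge\frac{c_1N}2\cdot\frac{c_1^N}2.$$
This proves the bound on $\Delta(z)$. ∎

*Proof of Theorem 1.2.* Take $2K=2^{1/\delta}$. We may assume that $n$ is large. Let $k$ be the largest index with $m_k\le c_0n$, where $c_0$ is so small that the points given by Lemma 2.4 at indices up to $k$ satisfy $|z|\le n$. Then $m_k\ge cn$. By Proposition 2.2 with $l=k$ and a constant $M$, and by (2.4),
$$\mathbb E\exp\big(|T(0,x)-\mu(x)|/(Cq_k)\big)\le2\qquad(|x|\le n).$$
In particular $\sigma_n,\Delta_n\le Cq_k$.

Let $k'$ be the last active index not exceeding $k$, or $0$ if there is none. Then $\sigma_n,\Delta_n\ge cq_{k'}$. This is Lemma 2.4 for large $k'$, and it is trivial for bounded $k'$. Finally, $m_k=(2K)^{k-k'}m_{k'}$, so $q_k/q_{k'}=(m_k/m_{k'})^\delta\le Cn^\delta$. ∎

*Proof of Theorem 1.3.* Clearly (3) implies (1) and (2). Assume (1) or (2), and take $2K=2^{1/\alpha}$. The sequence $m_kq_k^{-1/\alpha}$ is non-increasing and changes only at active indices. At large active indices Lemma 2.4 gives $q_k\le Cm_k^\alpha$. Therefore $m_k\asymp q_k^{1/\alpha}$ for all $k$.

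By (2.6), $\bar\varepsilon(\lambda)\le C\lambda^{1/\alpha-1}$ for all $\lambda>0$. The first inequality in (3) follows from (2.4) and Markov's inequality, on optimizing $\lambda$.

For the second, let $n=\mu(x)$, $s=tn^\alpha$ and $M=\lfloor c_0t^{1/(1-\alpha)}\rfloor$, with $c_0$ small. We may assume $M\ge1$. If $M>n$, then $s\ge c_0^{\alpha-1}n$, and (1.1) gives $\mathbb P(T(0,x)\ge s)\le e^{-s/2}$.

If $M\le n$, let $l$ be minimal with $Mm_l\ge n$. Then $Mq_l\le CM^{1-\alpha}n^\alpha\le Cc_0^{1-\alpha}s$. So $a\le s/2$ in Proposition 2.2, and
$$\mathbb P(T(0,x)\ge\mu(x)+s)\le e^{-s/(2b)}.$$
It remains to note that $s/(q_lM^{1-d})\ge cM^d$ and $l+1\le C\log(2+|x|)$. ∎

## 3. Preliminaries

Since the curvature of the limit shape is unknown, we let $\mu$ determine the shape of the blocks.

**Definition 4.** The *block* of level $k$ is the convex body
$$\mathcal K_k=\{y\in\mathbb R^d:D(y)+\eta_k\mu(y)\le q_k\}.$$
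We write $\|\cdot\|_k$ for the norm whose unit ball is the convex hull of $\mathcal K_k\cup-\mathcal K_k$.

From (2.6) we get $2\mathcal K_k\subset\mathcal K_{k+1}\subset2K\mathcal K_k$. Together with the definition, this gives
$$2\|y\|_{k+1}\le\|y\|_k\le2K\|y\|_{k+1},\qquad\frac{\mu(y)}{m_k}\le\|y\|_k\le\frac{D(y)+\eta_k\mu(y)}{q_k}\le3\mu(y).\tag{3.1}$$
Adding $\eta_kh=\eta_k\mu-\eta_kD$ to (2.5), and using $\eta_k\le\frac16$, we obtain
$$f_{1/q_k}[S(0,y)]+\eta_kh(y)\ge\tfrac16\big(D(y)+\eta_k\mu(y)\big)\ge\tfrac16q_k\|y\|_k.\tag{3.2}$$

We will use the volume bound, valid in any norm on $\mathbb R^d$: a ball of radius $r$ contains at most $(2r+1)^d$ points at mutual distances greater than $1$. We also need a standard form of the van den Berg–Kesten inequality.

**Lemma 3.1.** *Let $\Gamma_1,\dots,\Gamma_j$ be finite families of self-avoiding paths, and let $w(\gamma)=c_\gamma e^{-\lambda T(\gamma)}$ with constants $c_\gamma>0$. Then*
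$$\mathbb E\max\prod_{i=1}^jw(\gamma_i)\le\prod_{i=1}^j\mathbb E\max_{\gamma\in\Gamma_i}w(\gamma).$$
*The maximum on the left is over edge-disjoint $\gamma_i\in\Gamma_i$, and an empty maximum is $0$.*

*Proof.* One edge at a time, replace $\xi=e^{-\lambda t_e}$ by independent copies $\xi_1,\dots,\xi_j$, with $\Gamma_i$ using $\xi_i$. At most one of the paths uses $e$. So, given all other variables, the maximum changes from $\max(a_0,\xi\max_{i\ge1}a_i)$ to $\max(a_0,a_1\xi_1,\dots,a_j\xi_j)$, for some $a_i\ge0$. This does not decrease the expectation. When all edges have been treated, drop the disjointness condition and use independence. ∎

## 4. Frames and forced corrections

Let $R$ be a large constant. It is fixed in Section 5.1, and until then the constants $c,C$ do not depend on it. Let $S_k(x,y)$ be the minimum of $S(\gamma)$ over paths from $x$ to $y$ that stay in $\{v:\|v-x\|_k\le3R\}$.

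**Definition 5.** A *frame* of level $k$ is a basis $z_{k,1},\dots,z_{k,d}$ of $\mathbb R^d$, consisting of lattice vectors, such that for all $i$ and all $\alpha\in\mathbb R^d$,
$$\|z_{k,i}\|_k\le2R,\qquad|\alpha_i|\le\frac{51^d}R\Big\|\sum_j\alpha_jz_{k,j}\Big\|_k,\tag{4.1}$$
$$S_k(0,z_{k,i})\preceq(52Rq_k,\,q_k).\tag{4.2}$$

We construct frames by induction on the level. The frames below level $k$ provide corrections, and the corrections produce the frame of level $k$.

### 4.1. Forced corrections

**Lemma 4.1.** *Suppose that $R$ is large and that frames exist at all levels below $k$. Then $\mathbb Z^d$ can be partitioned into* cells *with the following properties.*

1. *A $\|\cdot\|_k$-ball of radius $r\ge1$ meets at most $R^Cr^d$ cells.*
2. *For each cell $Q$ there are lattice points $Q^\pm$ and non-negative increasing functions $Y_Q^\pm$ of the weights, with $\mathbb EY_Q^\pm\le q_k$, such that the following holds. Every $x\in Q$ is reached from $Q^-$ by a path with $S\le Y_Q^-$, and reaches $Q^+$ by a path with $S\le Y_Q^+$. All these paths lie in a deterministic set of $\|\cdot\|_k$-diameter at most $1$.*

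*Proof.* Let $l=k-\lceil2\log_2R\rceil$. If $l<0$, then $m_k\le R^C$. In this case we take the cells to be single points, with $Y^\pm_Q=0$.

Suppose $l\ge0$. Choose a maximal set of lattice points with mutual $\|\cdot\|_l$-distances greater than $R$, and call them centers. Assign each lattice point to a center within distance $R$. This defines the cells. Part 1 follows from (3.1) and the volume bound.

Let $Q$ have center $o$, and let $x\in Q$. Expand $x-o$ in the frame of level $l$ and keep the integer parts of the coefficients. Expand the remainder in the frame of level $l-1$, and continue down to level $0$. The remainder after level $s$ has $\|\cdot\|_s$-norm at most $2dR$. By (3.1) and (4.1) we obtain
$$x-o=\sum_{s=0}^l\sum_{i=1}^dn_{s,i}z_{s,i}+\rho,\qquad|n_{s,i}|\le A,\qquad|\rho|\le CR,$$
where the integer $A$ depends only on $d$ and $K$. Put
$$Q^\pm=o\pm A\sum_{s=0}^l\sum_{i=1}^dz_{s,i}.$$

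Start at $Q^-$. For $s=l,l-1,\dots,0$ and $i=1,\dots,d$, take $A+n_{s,i}\ge0$ steps $z_{s,i}$, each along a path that attains $S_s$. Finish with a fixed shortest lattice path of displacement $\rho$. This leads to $x$.

As $x$ varies in $Q$, there are at most $C^{l-s+1}$ possible steps of level $s$, and at most $C^{l+1}R^d$ possible final paths. Let $Y_s$ be the positive part of the largest value of $S_s$ among these steps. Let $Y'$ be the positive part of the largest value of $S$ among the final paths. Set $Y_Q^-=2dA\sum_sY_s+Y'$.

If $N$ variables are each $\preceq(a,b)$ with $a\ge0$, the positive part of their maximum has mean at most $a+b\log(N+1)$. So, by (4.2) and (1.1),
$$\mathbb EY_Q^-\le C\sum_{s=0}^lq_s(R+l-s+1)+C(R+l+1)\le CRq_l\le Cq_k/R\le q_k.$$

To go from $x$ to $Q^+$, expand $o-x$ in the same way and take the steps in the opposite order. By (3.1), all the paths stay within $\|\cdot\|_l$-distance $CR$ of $o$, hence within $\|\cdot\|_k$-distance $C/R$. ∎

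### 4.2. Skeletons

**Lemma 4.2.** *Make the assumptions of Lemma 4.1. Let $\lambda\in[1/q_k,2/q_k]$, and let $\varphi$ be a linear functional with $|\varphi|\le3\|\cdot\|_k$. Suppose that $f_\lambda[S(0,y)]\le q_k\varphi(y)$ for infinitely many $y\in\mathbb Z^d$. Then there is $z\in\mathbb Z^d$ with*
$$R/2\le\|z\|_k\le2R,\qquad f_\lambda[S_k(0,z)]\le q_k\varphi(z)+Cq_k\log R.$$

*Proof.* For a path from $x$ to $y$ write $S^\varphi(\gamma)=S(\gamma)-q_k\varphi(y-x)$. A *piece* is a self-avoiding path stopped when its $\|\cdot\|_k$-distance from its starting point first becomes at least $R$. By (3.1), that distance is then at most $R+C$.

Let $W(Q,Q')$ be the minimum of $S^\varphi$ over pieces from the cell $Q$ to the cell $Q'$, with $W=\infty$ if there is none. For each $Q$ it is finite for at most $N=R^C$ cells $Q'$.

Suppose that $\mathbb Ee^{-\lambda W(Q,Q')}\le1/(2N)$ for all pairs of cells. A self-avoiding path from $0$ to $y$ splits into $j\ge\|y\|_k/(2R)-1$ edge-disjoint pieces and a final part whose displacement has norm less than $R$. The final part has $S^\varphi\ge-R(m_k+3q_k)$. Sum over the sequences of cells containing the endpoints of the pieces, and apply Lemma 3.1. This gives
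$$\mathbb E\,e^{-\lambda(S(0,y)-q_k\varphi(y))}\le e^{\lambda R(m_k+3q_k)}\sum_{j\ge\|y\|_k/(2R)-1}2^{-j}.$$
The right side tends to $0$ as $|y|\to\infty$, contrary to the hypothesis.

Hence some pair satisfies $f_\lambda[W(Q,Q')]\le Cq_k\log R$. Let $z=(Q')^+-Q^-$. It is within distance $2$ of the displacement of every piece from $Q$ to $Q'$, so $R/2\le\|z\|_k\le2R$. Attach the corrections of Lemma 4.1 to both ends of the best piece. The resulting path stays within distance $3R$ of $Q^-$, and therefore
$$S_k(Q^-,(Q')^+)\le Y_Q^-+W(Q,Q')+Y_{Q'}^++q_k\varphi(z)+6q_k.$$
The lemma follows from (2.1) and translation invariance. ∎

### 4.3. Existence of frames

**Lemma 4.3.** *If $R$ is large enough, frames exist at all levels.*

*Proof.* Assume that they exist below level $k$, and omit the index $k$ from $q,m,\eta$ and the norm. Suppose that $z_1,\dots,z_{i-1}$ have been chosen, with $i\le d$. Take a linear functional $\varphi_i$ of norm $1$ that vanishes on them. After changing its sign if needed, there is $v\in\mathcal K_k$ with $\varphi_i(v)=1$.

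Let $\varphi=2\varphi_i-h/m$, so that $|\varphi|\le3\|\cdot\|$. Since $v\in\mathcal K_k$,
$$q\varphi(v)=2q-\eta h(v)\ge q+D(v).$$
If $y$ is a lattice point nearest to $nv$, then $f_{1/q}[S(0,y)]\le\mathbb ES(0,y)=nD(v)+o(n)$. So Lemma 4.2 applies with $\lambda=1/q$. Let $z_i$ be the point it provides. By (3.2),
$$\frac{qR}{12}\le f_{1/q}[S(0,z_i)]+\eta h(z_i)\le2q\varphi_i(z_i)+Cq\log R.$$
Thus $\varphi_i(z_i)\ge R/25$.

If $y=\sum\alpha_iz_i$, applying $\varphi_d$ gives $|\alpha_d|\le25\|y\|/R$. Hence $\|y-\alpha_dz_d\|\le51\|y\|$. Repeating this with $\varphi_{d-1},\dots,\varphi_1$ proves (4.1).

Finally, Lemma 4.2 gives $f_{1/q}[S_k(0,z_i)]\le7Rq$. By (2.6) and (3.1),
$$f_{2/q}[S_k(0,z_i)]\ge f_{2/q}[S(0,z_i)]\ge-\eta\mu(z_i)\ge-2Rq.$$
Now (2.3) gives (4.2). ∎

## 5. Speedup estimates

### 5.1. Proof of Proposition 2.3(1)

Let $\lambda=2/q_k$ and $\varphi=-h/(2m_k)$. By hypothesis there is $y\neq0$ with
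$$f_\lambda[S(0,y)]\le-\eta_k\mu(y)/2\le q_k\varphi(y).$$
By (2.1) the same holds for all positive integer multiples of $y$. Lemma 4.2 gives $z$ with $R/2\le\|z\|_k\le2R$ and
$$f_\lambda[S(0,z)]\le-\tfrac12\eta_kh(z)+Cq_k\log R.\tag{5.1}$$
Since $\lambda=1/q_{k-1}$, inequality (3.2) at level $k-1$ gives
$$f_\lambda[S(0,z)]+\eta_{k-1}h(z)\ge\tfrac16q_{k-1}\|z\|_{k-1}\ge q_kR/12.$$
Together with (5.1) and $\eta_k\le\eta_{k-1}\le K\eta_k$, this yields $h(z)\ge Rm_k/(13K)$. Also $\mu(z)\le2Rm_k$. Substituting in (5.1),
$$f_\lambda[S(0,z)]\le-q_k\Big(\frac R{26K}-C\log R\Big)\le-q_k$$
for large $R$. ∎

We now fix $R$, depending only on $d$, $K$ and the weight distribution. From here on, constants may depend on it.

### 5.2. Proof of Proposition 2.3(2)

Every path from $0$ to $\{h\ge r\}$ meets the set $L=\{y:r\le h(y)\le r+\mu(e_1)\}$. So $F_r\ge\inf_{y\in L}S(0,y)$.

Use the cells of Lemma 4.1 at level $k$, and let $Q_0$ be the one containing $0$. For a cell $Q$ that meets $L$, put $z_Q=Q^+-Q_0^-$. Then $h(z_Q)\le r+Cm_k$. By (2.1) and (3.2),
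$$f_{1/q_k}\Big[\min_{y\in Q}S(0,y)\Big]\ge f_{1/q_k}[S(0,z_Q)]-2q_k\ge q_k\Big(\frac{\|z_Q\|_k}6-\frac r{m_k}-C\Big).$$
Therefore $\mathbb Ee^{-F_r/q_k}\le Ce^{r/m_k}\sum_Qe^{-\|z_Q\|_k/6}$. The sum is bounded by a constant, by Lemma 4.1(1). ∎

## 6. The auxiliary path

### 6.1. Informal description

The auxiliary path climbs through the levels, taking about $M$ steps on each. How often it uses each frame vector is chosen at random. After one level its position is spread over about $M^d$ blocks. On the next level it therefore takes, on average, only about $M^{1-d}$ steps in any given block. The path then descends through the levels and undoes its random choices, so that its endpoint is deterministic. This is the random direction of [10, Section 7], used in both halves of the path.

### 6.2. The random direction

Fix an integer $M\ge1$, and let
$$w_k=M\sum_{s=0}^k\sum_{i=1}^dz_{s,i}.$$

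**Lemma 6.1.** *We have*
$$S(0,w_k)\preceq\big(CMq_k,\;C(1+q_kM^{1-d})\big).$$
*Moreover $D(w_k)\le CMq_k$, and there is a constant $k_0$ such that $cMm_k\le h(w_k)\le\mu(w_k)\le CMm_k$ for $k\ge k_0$.*

*Proof.* Let $U_{s,i}$ be independent and uniform on $\{0,\dots,M\}$. Starting from $0$, for $s=0,\dots,k$ and $i=1,\dots,d$, take $U_{s,i}$ steps $z_{s,i}$. Then, for $s=k,\dots,0$ and $i=1,\dots,d$, take $M-U_{s,i}$ steps $z_{s,i}$. This route ends at $w_k$.

Let $\pi_{s,i}(x)$ be the expected number of steps $z_{s,i}$ that start at $x$. Then $\pi_{s,i}$ has total mass $M$. Averaging the triangle inequality over the $U$'s gives
$$S(0,w_k)\le\sum_{s,i}G_{s,i},\qquad G_{s,i}=\sum_x\pi_{s,i}(x)\,S_s(x,x+z_{s,i}).\tag{6.1}$$

We claim that every set $A$ of $\|\cdot\|_s$-diameter at most $2R$ satisfies
$$\pi_{0,i}(A)\le C,\qquad\pi_{s,i}(A)\le CM^{1-d}\quad(s\ge1).\tag{6.2}$$
For $s=0$, the steps $z_{0,i}$ form two straight runs. By (4.1), only boundedly many of them start in $A$.

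For $s\ge1$, condition on all the $U$'s except those of level $s-1$. Each of the $M$ steps $z_{s,i}$ then starts at a fixed point plus $\sum_jU_{s-1,j}z_{s-1,j}$. The set $A$ has $\|\cdot\|_{s-1}$-diameter at most $4KR$. By (4.1), at most $C$ of the $(M+1)^d$ values of $(U_{s-1,j})_j$ put this starting point in $A$. This proves (6.2).

Now partition $\mathbb Z^d$ into sets $A$ of $\|\cdot\|_s$-radius at most $R$, around centers at mutual distances greater than $R$. By the volume bound, we can color these sets with $C$ colors so that centers of the same color are more than $8R$ apart. By (4.2), the part of $G_{s,i}$ coming from $A$ is
$$\preceq\big(Cq_s\pi_{s,i}(A),\;q_s\pi_{s,i}(A)\big).$$
Parts of the same color depend on disjoint sets of edges, so they are independent. Adding first within each color and then over the colors, we get
$$G_{s,i}\preceq\big(CMq_s,\;Cq_s\max_A\pi_{s,i}(A)\big).$$
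The first assertion follows from (6.1) and (6.2). It implies $D(w_k)\le\mathbb ES(0,w_k)\le CMq_k$.

The bound $\mu(w_k)\le CMm_k$ follows from (3.1) and (4.1). For the lower bound, take $v$ with $h(v)=\mu(v)=m_k$. Then $v\in\mathcal K_k$, and expanding $v$ in the frame shows that
$$\max_i\mu(z_{k,i})\ge cm_k.\tag{6.3}$$
By (4.2), $h(z_{s,i})\ge\mu(z_{s,i})-Cq_s$ for all $s$ and $i$. Hence $h(w_k)\ge Mm_k(c-C\eta_k)$. This suffices, because $\eta_k$ decays geometrically by (2.6). ∎

### 6.3. Proof of Proposition 2.2

If $l<k_0$, both parts follow from (1.1). Assume $l\ge k_0$.

*Part 1.* For $k=l,l-1,\dots,k_0$, append as many displacements $w_k$ as possible while keeping the total value of $h$ at most $r$. By Lemma 6.1, each level is used at most $C$ times, and at the end we are short of $r$ by at most $CM$. Finish with a straight lattice path of at most $CM$ edges, stopped when $h\ge r$.

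The variable $F_r$ is at most a constant plus the sum of $S$ over these displacements. Adding the bounds of Lemma 6.1 and (1.1) proves the claim.

*Part 2.* We follow Alexander's convex hull argument [2]. Write $w_k^h$ to show the dependence on $h$, and let $\mathcal W_k=\{w_k^h:h\in\mathcal H\}$. This is a bounded set of lattice points, hence finite. For $w\in\mathcal W_k$, the variable $T(0,w)-\mu(w)$ obeys the bound in Lemma 6.1, since $h\le\mu$.

For every $h\in\mathcal H$, Lemma 6.1 gives $h(w_k^h)/\mu(w_k^h)\ge1-C\eta_k$. After increasing $k_0$, we may assume $C\eta_k\le\frac12$ for $k\ge k_0$. By the separation theorem, the convex hull of $\{w/\mu(w):w\in\mathcal W_k\}$ contains the ball $\{\mu\le1-C\eta_k\}$. By Carathéodory's theorem, every $y\in\mathbb Z^d$ can therefore be written as
$$y=\sum_{i=0}^d\alpha_iv_i,\qquad v_i\in\mathcal W_k,\quad\alpha_i\ge0,\quad\sum_i\alpha_i\mu(v_i)\le(1+C\eta_k)\mu(y).$$
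Put $y'=y-\sum_i\lfloor\alpha_i\rfloor v_i$. Then $\mu(y')\le C_1Mm_{k-1}$, for a constant $C_1\ge1$ that does not depend on $y$. If $\mu(y)\le C_1Mm_k$, then also
$$\sum_i\lfloor\alpha_i\rfloor\le C,\qquad\sum_i\lfloor\alpha_i\rfloor\mu(v_i)+\mu(y')\le\mu(y)+CMq_k.$$

Start with $y=x$ and $k=l$, and iterate down to $k_0$. This writes $x$ as a sum of at most $C$ vectors from each $\mathcal W_k$ and a remainder of length at most $CM$. The $\mu$-lengths of these vectors add up to at most $\mu(x)+CMq_l$. The triangle inequality for $T$, Lemma 6.1 and (1.1) complete the proof. ∎

## 7. Proof of the main result

### 7.1. Active scales in the plane

For a unit vector $u$ let
$$\mu^*(u)=\max\{\langle u,y\rangle:\mu(y)\le1\},\qquad h_u=\langle u,\cdot\rangle/\mu^*(u)\in\mathcal H.$$
With $h=h_u$ and $r=n/\mu^*(u)$ we have $T_n^u=F_r+r$. The next lemma adapts the curvature argument of Newman and Piza [23].

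**Lemma 7.1.** *Let $d=2$ and $K=32$. For almost every $u$, the directional scales of $h_u$ have infinitely many active indices. So do the uniform scales.*

*Proof.* The norm $\mu^*$ is convex and homogeneous, so it has a second order expansion at almost every unit vector $u$. Fix such a $u$, let $u^\perp$ be a unit vector orthogonal to it, and let $h=h_u$. Constants may now depend on $u$. For some $\tau\in\mathbb R$ and all $|s|\le1$,
$$\langle u+su^\perp,y\rangle\le\mu(y)\big(\mu^*(u)+\tau s+Cs^2\big).$$
Thus $s(\langle u^\perp,y\rangle-\tau\mu(y))\le CD(y)+Cs^2\mu(y)$. Taking $s=\pm\sqrt{\eta_k}$ and using $\mu=h+D$, we get
$$|\langle u^\perp,y\rangle-\tau h(y)|\le C\sqrt{m_kq_k}\qquad(y\in\mathcal K_k).$$
The left side is the absolute value of a non-zero linear functional. Hence the ball $V=\{\|\cdot\|_k\le3R\}$ contains at most $Cm_k^{3/2}q_k^{1/2}$ edges.

Suppose that, for either kind of scales, only finitely many indices are active. Write $q=q_k$, with $k$ large. Then $m_k\asymp q^6$, and $V$ contains at most $Cq^{19/2}$ edges. By (6.3) there is a frame vector $z$ of level $k$ with $\mu(z)\ge cq^6$. Consider the event
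$$E=\{S_k(0,z)\le-q^{9/8}\}.$$
By (2.6) we have $\mathbb Ee^{-S(0,z)/q}\le C$. So $\mathbb P(E)\le Ce^{-q^{1/8}}$.

Let $\delta=q^{-19/4}$. Independently for each edge of $V$, with probability $\delta$, replace $t_e$ by its minimum with an independent copy. Let $\mathbb P'$ be the resulting law, and let $G$ be the distribution function of $t_e$. The density of $\mathbb P'$ with respect to $\mathbb P$ is $\prod_e(1+\delta(1-2G(t_e)))$. Its second moment is at most $(1+\delta^2)^{Cq^{19/2}}\le C$. Therefore
$$\mathbb P'(E)\le C\,\mathbb P(E)^{1/2}\to0\qquad(k\to\infty).\tag{7.1}$$

On the other hand, (4.2) shows that $S_k(0,z)\le53Rq$ with $\mathbb P$-probability at least $1/2$. A self-avoiding path attaining this minimum has at least $cq^6$ edges.

Choose $b_0<b_1$ with $G(b_0)=1/200$ and $G(b_1)=1/100$. The probability that some self-avoiding path of $j$ edges from $0$ has at least $j/2$ weights at most $b_1$ is bounded by $4^j2^j10^{-j}$. So, outside an event of probability $o(1)$, at least half the edges of our path have weight above $b_1$.

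The modification lowers each of these edges by at least $b_1-b_0$ with probability at least $\delta/200$, independently. With conditional probability $1-o(1)$, it therefore lowers the weight of the path by at least $c\delta q^6=cq^{5/4}$. Hence $\mathbb P'(E)\ge\frac12-o(1)$, which contradicts (7.1). ∎

### 7.2. Proof of Theorem 1.1

Use uniform scales for the family $(T(0,x))_x$, and the directional scales of $h_u$ for $(T_n^u)_n$.

We first check that, in each case of the theorem, some $K$ has infinitely many active indices. For part 1 this is Lemma 7.1. For part 2, suppose that every $K$ has only finitely many, so that $m_k\asymp(2K)^k$. Proposition 2.2 bounds the upper tail, and (2.4) or Proposition 2.3(2) bounds the lower tail. Together they show that the variance at distances up to $m_k$ is at most $Cq_k^2$. The variance at distance $n$ is thus $O(n^{2/\log_2(2K)})$ for every $K$. This is the excluded case.

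Fix such a $K$, and let $k\to\infty$ through active indices. Take $h$ and $z$ from Proposition 2.3(1). For the first family put
$$Z_k=(T(0,z)-\mu(z))/q_k.$$
For the second put $n=\lfloor\langle z,u\rangle\rfloor$, $r=n/\mu^*(u)$ and $Z_k=F_r/q_k$. In both cases the index, $z$ or $n$, tends to infinity, and
$$Z_k\le(S(0,z)+C)/q_k.\tag{7.2}$$

*Upper tail.* Fix $j\ge0$. Apply Proposition 2.2 with $l=k-j$ and $M=\lceil C(2K)^j\rceil$. Since $(l+1)/q_k\to0$, for large $k$ we obtain
$$Z_k\preceq\big(CK^j,\;CK^j(2K)^{-jd}\big).\tag{7.3}$$

*Lower tail.* Apply (2.4) or Proposition 2.3(2) at level $k-j$. For each $j$ this gives
$$\sup_{k\ge j}\mathbb E\,e^{-2^jZ_k}<\infty.\tag{7.4}$$
For a bound in the other direction, write $f_\lambda=f_\lambda[S(0,z)]$. Since $f_0\ge0$, inequality (2.2) implies
$$f_{2\lambda}\le\Big(1+\frac1{1+4\kappa\lambda}\Big)f_\lambda.$$
Start from $f_{2/q_k}\le-q_k$ and iterate. For fixed $j\ge1$ we get $f_{2^j/q_k}\le-(2^{j-1}-o(1))q_k$. By (7.2),
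$$\liminf_{k\to\infty}\mathbb E\,e^{-2^jZ_k}\ge\exp(4^j/2).\tag{7.5}$$

*Conclusion.* By (7.3) and (7.4) with $j=0$, the $Z_k$ have uniformly bounded exponential tails. Pass to a subsequence along which they converge in law, with all moments, to a variable $Z$.

By (7.4), the variables $e^{-2^jZ_k}$ are uniformly integrable for each $j$. So (7.5) gives $\mathbb Ee^{-2^jZ}\ge\exp(4^j/2)$ for all $j\ge1$. In particular $Z$ is not constant. By (7.3),
$$\mathbb P(Z>CK^j)\le\exp\big(-c(2K)^{jd}\big)\qquad(j\ge0).$$
Hence $\mathbb P(Z>t)\le Ce^{-ct^\beta}$ with
$$\beta=d\,\frac{\log 2K}{\log K}>d\ge2.$$
The variables $Z_k$, normalized to have mean $0$ and variance $1$, converge to $(Z-\mathbb EZ)/\sqrt{\operatorname{Var}Z}$. This limit has both properties in Definition 2, so the family is skewed. ∎

## References

[1] K. S. Alexander. A note on some rates of convergence in first-passage percolation. *Ann. Appl. Probab.* 3 (1993).

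[2] K. S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. *Ann. Probab.* 25 (1997).

[3] S. Armstrong and A. Bou-Rabee. Fluctuation bounds for rotationally invariant first-passage percolation. arXiv:2610.42124.

[4] A. Auffinger and M. Damron. A simplified proof of the relation between scaling exponents in first-passage percolation. *Ann. Probab.* 42 (2014).

[5] A. Auffinger, M. Damron and J. Hanson. Rate of convergence of the mean for sub-additive ergodic sequences. *Adv. Math.* 285 (2015).

[6] A. Auffinger, M. Damron and J. Hanson. *50 Years of First-Passage Percolation.* University Lecture Series 68, AMS, 2017.

[7] R. Basu, V. Sidoravicius and A. Sly. Rotationally invariant first passage percolation: concentration and scaling relations. arXiv:2312.14143.

[8] R. Basu, V. Sidoravicius and A. Sly. Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier. arXiv:2604.01214.

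[9] I. Benjamini, G. Kalai and O. Schramm. First passage percolation has sublinear distance variance. *Ann. Probab.* 31 (2003).

[10] N. Berger. Slowdown estimates for ballistic random walk in random environment. *J. Eur. Math. Soc.* 14 (2012).

[11] M. Boué and P. Dupuis. A variational representation for certain functionals of Brownian motion. *Ann. Probab.* 26 (1998).

[12] S. Chatterjee. The universal relation between scaling exponents in first-passage percolation. *Ann. of Math.* 177 (2013).

[13] S. Chatterjee and P. S. Dey. Central limit theorem for first-passage percolation time across thin cylinders. *Probab. Theory Related Fields* 156 (2013).

[14] W.-K. Chen. A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses. arXiv:2311.08351.

[15] M. Damron, J. Hanson and P. Sosoe. Subdiffusive concentration in first-passage percolation. *Electron. J. Probab.* 19 (2014).

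[16] M. Damron and N. Kubota. Rate of convergence in first-passage percolation under low moments. arXiv:1406.3105.

[17] S. Ganguly and M. Hegde. Optimal tail exponents in general last passage percolation via bootstrapping and geodesic geometry. *Probab. Theory Related Fields* 186 (2023).

[18] K. Johansson. Shape fluctuations and random matrices. *Comm. Math. Phys.* 209 (2000).

[19] H. Kesten. Aspects of first passage percolation. *Lecture Notes in Math.* 1180, Springer, 1986.

[20] H. Kesten. On the speed of convergence in first-passage percolation. *Ann. Appl. Probab.* 3 (1993).

[21] H. Kesten and Y. Zhang. A central limit theorem for "critical" first-passage percolation in two dimensions. *Probab. Theory Related Fields* 107 (1997).

[22] Z. Liu and Z. Xie. Moments comparison inequalities for critical 2d stochastic heat flow, polymers and GMC. arXiv:2609.12820.

[23] C. M. Newman and M. S. T. Piza. Divergence of shape fluctuations in two dimensions. *Ann. Probab.* 23 (1995).

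[24] G. Paouris and P. Valettas. A Gaussian small deviation inequality for convex functions. *Ann. Probab.* 46 (2018).
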